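# Abelian varieties over ℚ that are isogenous to no Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every g ≥ 4 we construct absolutely simple principally polarized abelian varieties of dimension g over ℚ that are not geometrically isogenous to any Jacobian. We give one of them, of dimension 5, by an explicit equation.

## 1. Introduction

Isogenies and endomorphisms are taken over $\overline{\mathbb Q}$. We write ppav for "principally polarized abelian variety".

**Previous results.** Katz and Oort asked whether, for g ≥ 4, some g-dimensional abelian variety over $\overline{\mathbb Q}$ is isogenous to no Jacobian.

- Chai and Oort [CO] proved this conditionally, and Tsimerman [T1] unconditionally, using CM points.
- Masser and Zannier [MZ] found Hodge generic examples over number fields of degree at most $2^{16g^4}$. When $\mathcal A_g$ is unirational, as for g = 4, 5, their method works over a field of definition of the parametrization. This route is closed for g ≥ 7, where $\mathcal A_g$ is of general type.
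- Shankar and Tsimerman [ST] gave another proof over number fields. Tsimerman [T2] found examples over $\overline{\mathbb Q}$ that are not quotients of Jacobians of dimension less than 2g.
- Abelian varieties with no power isogenous to a Jacobian exist over ℂ [GS] and over $\overline{\mathbb Q(t)}$ [GSh].

To my knowledge, it was open whether examples exist over ℚ in every dimension, and no explicit example was known over any number field. We settle both problems.

**Theorem A.** For every g ≥ 4 there are infinitely many pairwise non-isogenous g-dimensional ppavs A over ℚ, with End(A) = ℤ and adelic Galois image $\mathrm{GSp}_{2g}(\hat{\mathbb Z})$, such that:

1. A is not isogenous to the Jacobian of any curve over $\overline{\mathbb Q}$.
2. For $1\le k<2^g$, the power $A^k$ is not isogenous to the Jacobian of any curve defined over a number field of degree less than $2^g$.

**Theorem B.** Let A/ℚ be the Prym variety of the involution z ↦ −z of the genus 10 curve
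$$17z^2w^3+(63z^8-51)\,w+315z^4+255=0 .$$
Then A is a ppav of dimension 5 with End(A) = ℤ, and A is isogenous to no Jacobian.

These varieties are simple, so Jacobians of curves of compact type are excluded as well. Unlike the earlier arguments over number fields, ours is specific to Jacobians and does not treat arbitrary subvarieties of $\mathcal A_g$.

Both theorems rest on the following criterion. A *Lagrangian* in $T_\ell A$ is an isotropic direct summand of rank g. Toric and cographic lattices are defined in §3.

**Theorem C.** Let A be a ppav of dimension g ≥ 4 over a number field K with absolute Galois group $G_K$. Suppose that:

- (i) for every odd prime ℓ, the image of $G_K$ on A[ℓ] contains $\mathrm{Sp}_{2g}(\mathbb F_\ell)$;
- (ii) $G_K$ acts transitively on the Lagrangians of $T_2A$;
- (iii) at some finite place, the toric lattice of A is not cographic.

Then End(A) = ℤ and A is isogenous to no Jacobian.

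**Method.** To prove that certain hyperelliptic Jacobians have no extra endomorphisms, Zarhin [Z] replaces the Galois group by a minimal cover of a simple group visible on torsion points. The Feit–Tits theorem then forces this cover to act trivially on the endomorphism algebra. We apply his idea to three other objects: the Tate modules at the other primes, the branch points of a trigonal curve, and the group of homomorphisms to a Jacobian. (In the first two cases Goursat's lemma is an alternative.)

The first application lets us conjugate a hypothetical isogeny one prime at a time. Our main new observation is that some conjugate of the isogeny then merely *rescales* the toric lattice.

The use of large Galois images to sweep out Hecke orbits appears in [P] and [ST]. Non-cographic degenerations were used over ℂ in [Gw] and [EGS], and ours are of Friedman–Smith type [FS]. Forcing large images by local conditions, as in §6, follows Hall [Ha] and Anni–Dokchitser [AD].

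## 2. Minimal covers

A surjection H → S onto a nonabelian finite simple group is a *minimal cover* if no proper closed subgroup of H maps onto S. We use three published results.

- **[FT], see also [KL].** Let k be algebraically closed. If a finite minimal cover of S has a nontrivial homomorphism to $\mathrm{PGL}_d(k)$, then S embeds either in $\mathrm{PGL}_{d'}(k)$ with d′ ≤ d, or in $\mathrm{Sp}_{2m}(\mathbb F_2)$ with $2^m\le d$.
- **[LS].** For g ≥ 4, a nontrivial projective representation of $\mathrm{PSp}_{2g}(\mathbb F_\ell)$ in characteristic different from ℓ has degree at least $(\ell^g-1)/2$ if ℓ is odd, and at least $2^{g-2}(2^{g-1}-1)$ if ℓ = 2.
- **[L2, Theorem 1].** For g ≥ 2, no proper closed subgroup of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ maps onto $\mathrm{Sp}_{2g}(\mathbb F_\ell)$.

**Lemma 2.1.** Let g ≥ 4, and let a profinite group G surject continuously onto $S=\mathrm{PSp}_{2g}(\mathbb F_\ell)$. Then G has a closed subgroup H that is a minimal cover of S. The group H has no nontrivial prosolvable quotient. Every continuous representation of H with finite image, of dimension less than $2^g$ and in characteristic different from ℓ, is trivial.

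*Proof.* The subgroup exists by Zorn's lemma and compactness. A proper open normal subgroup of H has trivial image in S. So every nontrivial finite quotient of H is again a minimal cover of S, and in particular is not solvable.

A nontrivial representation is therefore projectively nontrivial. Both bounds of [LS] are at least $2^g$. Comparing orders shows that S can embed in $\mathrm{Sp}_{2m}(\mathbb F_2)$ only if m ≥ g. Now apply [FT]. ∎

**Corollary 2.2.** Let $\rho:G\to\mathrm{GSp}_{2g}(\hat{\mathbb Z})$ be continuous, with g ≥ 4, and suppose that its image modulo ℓ contains $\mathrm{Sp}_{2g}(\mathbb F_\ell)$. Then G contains a minimal cover $H_\ell$ of $\mathrm{PSp}_{2g}(\mathbb F_\ell)$ with
$$\rho(H_\ell)=\mathrm{Sp}_{2g}(\mathbb Z_\ell)\times\prod_{\ell'\ne\ell}\{1\}.$$

*Proof.* Apply the lemma to the preimage of $\mathrm{Sp}_{2g}(\mathbb F_\ell)$. The multiplier is trivial on $H_\ell$. Since $2g<2^g$, the image modulo any ℓ′ ≠ ℓ is trivial. The ℓ′-adic image is then a pro-ℓ′ group, hence trivial. The image modulo ℓ has index at most 2 in the perfect group $\mathrm{Sp}_{2g}(\mathbb F_\ell)$, so it is the whole group, and [L2] applies. ∎

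## 3. Toric lattices and the proof of Theorem C

Let P be a polarized abelian variety over $\overline{\mathbb Q}_p$, with Tate module $TP=\prod_\ell T_\ell P$. Let X(P) be the character group of the toric part of its semistable reduction. The monodromy pairing and the polarization make X(P) a Euclidean lattice. We call it the *toric lattice* and consider it up to scaling. We use the following standard facts [SGA7, Exposé IX].

**(T1)** The Tate module of the toric part, $W(P)=\mathrm{Hom}(X(P),\hat{\mathbb Z}(1))$, is functorially an isotropic direct summand of TP. Isogenies induce isomorphisms on W ⊗ ℚ.

**(T2)** Multiplying the polarization by a positive integer rescales X(P). If f : P′ → P has finite kernel and P′ carries the pulled-back polarization, then $f^*:X(P)_{\mathbb R}\to X(P')_{\mathbb R}$ is an orthogonal projection.

**(T3)** The toric lattice of a Jacobian is $H_1(\Gamma,\mathbb Z)$ with the form $\sum_e l_e x_e^2$. Here Γ is the dual graph of a semistable model, $x_e$ is the coefficient of the edge e, and $l_e>0$ is the thickness of the corresponding node.

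A lattice of the form in (T3), for some finite graph with positive edge lengths, is called *cographic*. Let $D_n\subset\mathbb Z^n$ be the lattice of vectors with even coordinate sum.

**Lemma 3.1.** If n ≥ 4 and M is a nonzero Euclidean lattice, then $D_n\otimes M$ is not cographic.

*Proof.* In a graph, every cycle modulo 2 is an edge-disjoint union of circuits, so it lifts to a cycle with coefficients 0, ±1. Hence a vector of a cographic lattice that is shortest in its class modulo 2 has $|x_e|\le1$ for every edge e.

Let v be a shortest nonzero vector of M, and view $D_n\otimes M$ inside $M^n$. Let u be one of the vectors $2\varepsilon_i$ or $\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4$. Then u ⊗ v is shortest in its class modulo $2(D_n\otimes M)$. Indeed, in the first case the class consists of nonzero vectors of $2M^n$. In the second case each member of the class has at least four nonzero coordinates.

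Suppose that the lattice is cographic. For each edge e, the functional $u\mapsto x_e(u\otimes v)$ lies in $D_n^*=\mathbb Z^n\cup(\mathbb Z+\frac12)^n$. Testing on the vectors $2\varepsilon_i$ shows that it is zero or has all coordinates ±½. In the latter case it takes the value 2 on one of the other test vectors, which is impossible. So every $x_e$ vanishes on $D_n\otimes v$, a contradiction. ∎

**Lemma 3.2.** Let T be a self-dual lattice in a symplectic $\mathbb Q_\ell$-space. Let Λ be a lattice that is self-dual for $\ell^\nu$ times the form, and put μ = ⌊ν/2⌋. Then there is a Lagrangian L ⊂ T with $\Lambda\cap \mathbb Q_\ell L=\ell^{-\mu}L$.

*Proof.* By the symplectic elementary divisor theorem, T has a symplectic basis $e_i,f_i$ such that the vectors $\ell^{-a_i}e_i,\ \ell^{-b_i}f_i$ form a basis of Λ, where $a_i+b_i=\nu$ and $a_i\le b_i$. Then $a_i\le\mu\le b_i$. The vectors $w_i=\ell^{\mu-a_i}e_i+f_i$ span a Lagrangian L of T. The vectors
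$$\ell^{-\mu}w_i=\ell^{-a_i}e_i+\ell^{\,b_i-\mu}\,(\ell^{-b_i}f_i)$$
span a direct summand of Λ. ∎

**Proof of Theorem C.** By Corollary 2.2, the 3-adic image contains $\mathrm{Sp}_{2g}(\mathbb Z_3)$. Open subgroups of this group have scalar centralizer, so End(A) = ℤ.

Suppose that φ : A → J is an isogeny to a Jacobian. Since End(A) = ℤ, the principal polarization of J pulls back to N times that of A, for some N ≥ 1. The lattice $\Lambda=\varphi^{-1}(TJ)\subset TA\otimes\mathbb Q$ contains TA and is self-dual for N times the Weil pairing. For each ℓ dividing N, choose $L_\ell$ and $\mu_\ell$ by Lemma 3.2. Put $m=\prod\ell^{\mu_\ell}$.

Fix an embedding $\overline K\subset\overline{\mathbb Q}_p$ at which (iii) holds, and write $W=W(A)=\prod W_\ell$. Each $W_\ell$ lies in a Lagrangian.

There is $\sigma\in G_K$ with $W_\ell\subset\sigma L_\ell$ for all ℓ dividing N. To find it, first arrange this at 2 using (ii). Then, for each odd ℓ dividing N, multiply σ by a suitable element of $H_\ell$. By Corollary 2.2, this group is transitive on the Lagrangians at ℓ and acts trivially at all other primes. Since $\Lambda_\ell=T_\ell A$ for ℓ ∤ N, we obtain
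$$\sigma\Lambda\cap(W\otimes\mathbb Q)=m^{-1}W.\tag{1}$$

The conjugate isogeny ${}^\sigma\varphi:A\to{}^\sigma J$ has lattice σΛ, and ${}^\sigma J$ is again a Jacobian. By (T1), ${}^\sigma\varphi$ identifies the left side of (1) with $W({}^\sigma J)$. Thus the induced map $X({}^\sigma J)\to X(A)$ is m times an isomorphism of abelian groups. By (T2), this isomorphism preserves the forms up to scaling. So X(A) is cographic by (T3), contrary to (iii). ∎

## 4. A rational family of Prym varieties

Fix g ≥ 4, and put h = ⌈g/2⌉ − 1 and n = ⌊g/2⌋ + 2. Consider polynomials
$$F=\sum_{i=0}^3a_i(x)w^i,\qquad \deg a_i\le\begin{cases}h+2&\text{if } g\text{ is even},\\ h+3-i&\text{if } g\text{ is odd}.\end{cases}$$
They define trisections $C_F$ of arithmetic genus g on a surface ruled over the x-line. For even g the surface is $\mathbb P^1\times\mathbb P^1$. For odd g it is the blown-up plane, with fibre coordinate w/x at x = ∞.

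Suppose that $C=C_F$ is smooth and that x is ramified over 0 and ∞. Then
$$\operatorname{div}(x)=2s_0+t_0-2s_\infty-t_\infty.\tag{2}$$
The double cover $\tilde C\to C$ given by z² = x is branched exactly at $t_0$ and $t_\infty$. Let ι be its involution and $A_F\subset\operatorname{Jac}\tilde C$ its Prym variety.

By [Mu], $A_F$ has dimension g and the restricted polarization is twice a principal one. Its homology is the ι-anti-invariant part of $H_1(\tilde C)$, with half the intersection form. Pullback gives an isomorphism
$$(\operatorname{Jac}C)[2]\cong A_F[2].\tag{3}$$

**Lemma 4.1.** Let p be odd, and let F as above have coefficients in $\mathbb Z_p$ and define a regular scheme. Suppose that the special fibre is E ∪ B, where E is a section and B is a smooth bisection of positive genus, ramified over 0 and ∞. Suppose that E and B meet transversally in n points, none of them over 0 or ∞. Then the toric lattice of $A_F$ is $D_n$.

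*Proof.* Formula (2) holds on the model, with four disjoint sections in the smooth locus. The double cover therefore extends to a cover of the model that is branched only along $t_0$ and $t_\infty$.

The preimage of E is smooth and connected, since the cover is branched there. The preimage of B is an étale cover of B. It is connected because x is not a square on B, as B has positive genus. So the dual graph for $\tilde C$ has two vertices joined by 2n edges of length 1, and ι exchanges the edges in pairs. Its cycle lattice is
$$\Big\{(u,u')\in\mathbb Z^n\times\mathbb Z^n:\ \sum_i(u_i+u_i')=0\Big\}.$$

The module $TA_F$ is a direct summand of $T\operatorname{Jac}\tilde C$. So (T1) shows that the cycle lattice maps onto $X(A_F)$. By (T2), this map is the orthogonal projection to the anti-invariant subspace. Up to scaling it is (u,u′) ↦ u − u′, and its image is $D_n$. ∎

Now fix $s_0$ to be the point x = w = 0. Fix $s_\infty$ to be the point over x = ∞ with w = ∞ if g is even, and with w/x = 0 if g is odd. Let 𝒱 be the vector space of those F whose restrictions to the two fibres vanish doubly at $s_0$ and $s_\infty$. Let U ⊂ 𝒱 be the open set where the discriminant of F in w has 2g + 4 distinct zeros on $\mathbb P^1$. The varieties $A_F$ form a family of ppavs over U, defined over ℚ.

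**Proposition 4.2.** The set U is nonempty, and the arithmetic monodromy group of this family is $\mathrm{GSp}_{2g}(\hat{\mathbb Z})$.

*Proof.* The multiplier is the cyclotomic character, which is surjective. By Corollary 2.2, it suffices to show that the geometric monodromy maps onto $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ for every ℓ.

*Reduction to a Hurwitz space.* Let ℋ be the complex Hurwitz space of connected triple covers of $\mathbb P^1$ that are simply branched over 0, ∞ and 2g + 2 further points. It is a finite covering of the configuration space of 2g + 2 points in $\mathbb C^*$.

A triple cover is given by a binary cubic form on a rank 2 bundle, uniquely up to automorphisms of the bundle. For a general cover the bundle is balanced (Maroni; see [Mi]), which means that the cover is some $C_F$. This condition is $\mathrm{PGL}_2$-invariant, so it also holds on a dense open subset of ℋ.

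The forms with double roots over 0 and ∞ make up an irreducible variety. The automorphism group of the bundle has a dense orbit on the possible pairs of double roots, namely the orbit of $(s_0,s_\infty)$. Thus U → ℋ has dense image. In particular U is nonempty and ℋ is irreducible.

The fibres of U → ℋ are orbits of the stabilizer of $(s_0,s_\infty)$. This stabilizer is the unit group of a finite-dimensional algebra, so it is connected. Therefore $\pi_1(U(\mathbb C))\to\pi_1(\mathcal H)$ is surjective, and we may compute on ℋ.

*Odd ℓ.* Take the cover with monodromy (23) at 0 and ∞, and with monodromy (12) at 2g + 2 points of a disc in $\mathbb C^*$. A chain of 2g arcs joining successive branch points in the disc lifts to a chain of loops $c_1,\dots,c_{2g}$ in C.

The cover $\tilde C\to C$ is trivial over the disc, so each $c_i$ has two lifts $c_i^\pm$. The classes $\delta_i=c_i^+-c_i^-$ satisfy $\langle\delta_i,\delta_{i+1}\rangle=\pm1$ in $H_1(A_F,\mathbb Z)$, and nonadjacent classes are orthogonal. They therefore form a basis.

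The half twist along the i-th arc lifts to the product of the Dehn twists about $c_i^+$ and $c_i^-$. It acts on $H_1(A_F,\mathbb Z)$ as the transvection $y\mapsto y\pm\langle y,\delta_i\rangle\delta_i$. By [AC], these transvections generate a group containing the level 2 subgroup of $\mathrm{Sp}_{2g}(\mathbb Z)$. This settles the odd primes.

*The prime 2.* By Hilden's theorem [Hi], every mapping class of C is represented by a lift of a homeomorphism of the sphere that preserves the branch set. Let G be the image of the group of liftable mapping classes in $\mathrm{Sp}(H_1(C,\mathbb F_2))\times S_{2g+4}$. It surjects onto the first factor.

Since $2g+4<2^g$, Lemma 2.1 shows that a minimal cover inside G acts trivially on the branch points. So the liftable classes that fix 0 and ∞ already map onto $\mathrm{Sp}_{2g}(\mathbb F_2)$. These classes come from loops in ℋ, and (3) finishes the proof. ∎

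## 5. Proof of Theorem A

Choose b, c ∈ ℤ[x] of degree h with xbc squarefree. The bisection B : b(x)w² = xc(x) is smooth of genus h ≥ 1, and it is ramified at $s_0$ and $s_\infty$. Let E be a general section over ℚ, of bidegree (1,1) if g is even and a line if g is odd. It meets B transversally in n points, none of them over 0 or ∞. Let $F_0\in\mathcal V(\mathbb Z)$ define E ∪ B.

The space 𝒱 contains all forms that vanish on the two fibres over 0 and ∞, so it has no base points elsewhere. Choose $F_1\in\mathcal V(\mathbb Z)$ vanishing at none of the n intersection points. For every sufficiently large prime p, each integral F ∈ U with
$$F\equiv F_0+pF_1\pmod{p^2}\tag{4}$$
satisfies the hypotheses of Lemma 4.1.

We use the following case of [L1, Theorem 1.1]. If a family of ppavs of dimension g ≥ 3 over a dense open subset of affine space over ℚ has monodromy $\mathrm{GSp}_{2g}(\hat{\mathbb Z})$, then the integral points whose fibre has this full Galois image have density 1. (The index $\delta_{\mathbb Q}$ in that theorem is 1 because $\mathrm{Sp}_{2g}(\hat{\mathbb Z})$ is perfect.)

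The class (4) has positive density. By Proposition 4.2, it therefore contains an F for which $A=A_F$ has full Galois image. The toric lattice of A at p is $D_n$. Lemma 3.1 and Theorem C give End(A) = ℤ and assertion 1.

The finite set of primes at which the toric lattice is nonzero is an isogeny invariant. Since p can be arbitrarily large, we obtain infinitely many isogeny classes.

For assertion 2, let J be the Jacobian of a curve over a number field K with $[K:\mathbb Q]<2^g$. Suppose that J is isogenous to $A^k$ with $1\le k<2^g$. Then M = Hom(A,J) has rank k, and $G_K$ acts on it through a finite quotient. By Lemma 2.1, each $H_\ell\subset G_{\mathbb Q}$ fixes the embeddings of K, so it lies in $G_K$. By the same lemma, it acts trivially on M.

Hence the lattice $T_\ell J\subset T_\ell A\otimes M\otimes\mathbb Q$ is stable under $\mathrm{Sp}(T_\ell A)\otimes1$. This group spans $\mathrm{End}(T_\ell A)$ over $\mathbb Z_\ell$. So $T_\ell J=T_\ell A\otimes M'_\ell$ for some lattice $M_\ell'\supset M\otimes\mathbb Z_\ell$. The inclusion is an equality, because a homomorphism that kills A[ℓ] is divisible by ℓ.

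Thus evaluation is an isomorphism $A\otimes M\cong J$. Since End(A) = ℤ, the polarization of J is the tensor product of that of A with a positive definite form on M. The toric lattice of J above p is therefore $D_n\otimes M^*$. This contradicts (T3) and Lemma 3.1. ∎

## 6. Proof of Theorem B

Take g = 5 and
$$F=17xw^3+63x^4w-51w+255+315x^2 .$$
Write $M_1,\dots,M_5$ for the five terms, in this order. Over both x = 0 and x = ∞, this cubic has a double root at w = ∞. So $A=A_F$ is a Prym variety as in the beginning of §4; the smoothness of $C=C_F$ follows from Step 1. We verify the hypotheses of Theorem C. Let $\Gamma_\ell$ be the Galois image on A[ℓ].

### Step 1. The prime 5

We have
$$F=w\,(17xw^2+63x^4-51)+15\,(21x^2+17).$$
Modulo 5 this is the union of a section and a smooth bisection of genus 2, ramified over 0 and ∞. They meet transversally at the four points w = 0, x⁴ = 2. At these points 21x² + 17 ≡ x² + 2 is nonzero, so the model is regular.

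By Lemma 4.1 and its proof, A is semistable at 5 with toric lattice $D_4$. With Lemma 3.1, this proves (iii).

### Step 2. Semistability at p ∉ {2, 3, 5, 7, 17}

The reduction of C modulo p is smooth over x = 0 and x = ∞, and at points with w = 0. At any singular point, the equations $F=xF_x=wF_w=0$ give
$$(M_1,\dots,M_5)=\tfrac{255}{8}\,\big(4+4u,\ -1-5u,\ -11-7u,\ 8,\ 8u\big),\qquad u=\tfrac{21}{17}x^2 .$$
In particular, u determines the point:
$$w=\frac{5(11+7u)}8,\qquad x=\frac{768(1+u)}{25(11+7u)^3}.\tag{5}$$
The identity $21M_2M_4^2+17M_3M_5^2=0$ shows that u is a root of
$$\alpha(u)=119u^3+187u^2+105u+21 .$$
The Hessian determinant with respect to $x\partial_x$ and $w\partial_w$ equals $-32(255/8)^2\beta(u)$, where $\beta(u)=35u^2+38u+11$. We have
$$175\alpha-(595u+289)\beta=16(53u+31),$$
$$53^2\beta=(53u+31)(1855u+929)+2100 .$$
So α and β have no common root modulo p, and all singularities are nodes. As in Lemma 4.1, the double cover is branched along two disjoint sections in the smooth locus. Hence $\tilde C$ and A are semistable at p.

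### Step 3. Transvections at 23 and 31

The factorizations of α into irreducibles are
$$\alpha\equiv4(u-12)(u^2+7u+1)\pmod{23},$$
$$\alpha\equiv26(u-20)(u^2-5u+3)\pmod{31}.$$
By (5), a singular point satisfies
$$21\cdot768^2(1+u)^2=17\cdot625\,u\,(11+7u)^6 .$$
For a root of the quadratic factor, the norms of the two sides to $\mathbb F_p$ are 2 and 1 when p = 23, and 2 and 12 when p = 31. So these roots give no singular point.

The linear factors give the singular points (x,w) = (6,−1) modulo 23 and (11,13) modulo 31. The values
$$F(6,-1)=-23\cdot3048,\qquad F(11,13)=31\cdot401275$$
are not divisible by p², so both models are regular.

Both special fibres are geometrically irreducible. Otherwise the fibre would contain a section of the ruled surface. Such a section avoids the two smooth ramification points with w = ∞, so it expresses w as a polynomial of degree at most 1 in x. Substitution rules this out.

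Thus $\tilde C$ has a regular model whose special fibre is irreducible, with two nodes exchanged by ι. The vanishing cycles γ and ιγ are part of a basis of $T_\ell\operatorname{Jac}\tilde C$. By the Picard–Lefschetz formula, for ℓ ≠ p some inertia element acts on $T_\ell A$ by
$$y\mapsto y+\kappa\langle y,\delta\rangle\delta,\qquad\delta=\gamma-\iota\gamma\ \text{ primitive},\quad\kappa\in\mathbb Z_\ell^\times.\tag{6}$$
In particular, every $\Gamma_\ell$ contains a transvection.

### Step 4. The primes 3, 7 and 17

Substitute $x\mapsto p^\xi x$ and $w\mapsto p^\eta w$, and keep the terms of least valuation.

| p | (ξ, η) | surviving monomials | r |
|---|---|---|---|
| 3 | (−4/11, 5/11) | xw³, x⁴w, 1 | 11 |
| 7 | (−3/11, 1/11) | xw³, x⁴w, 1 | 11 |
| 17 | (2/5, −1/5) | xw³, w, x² | 5 |
| 17 | (1/7, −2/7) | xw³, x⁴w, x² | 7 |

Each trinomial defines a $\mu_r$-cover of a line, totally ramified at three points. This curve has genus (r − 1)/2 and occurs in the stable reduction of C. Inertia acts on it through a surjection onto $\mu_r$. A generator of $\mu_r$ has the cyclotomic polynomial $\Phi_r$ as characteristic polynomial on its first cohomology.

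At each of the three primes the genera add up to 5. So Jac C has potentially good reduction, and inertia acts tamely. A generator has characteristic polynomial $\Phi_{11}$ for p = 3, 7, and $\Phi_5\Phi_7$ for p = 17.

For ℓ ≠ p, the characteristic polynomials of inertia elements on $T_\ell A$ are products of cyclotomic polynomials and are independent of ℓ [SGA7, IX, 4.3]. By (3), wild inertia acts trivially on A[2], hence on $T_2A$, and hence on $T_\ell A$ for all ℓ ≠ p. Again by (3), a generator $\sigma_p$ of tame inertia has characteristic polynomial $\Phi_{11}(\pm X)$ or $\Phi_5(\pm X)\Phi_7(\pm X)$, respectively.

Put $\tau_p=\sigma_p^2$. It has characteristic polynomial $\Phi_{11}$ for p = 3, 7, and $\Phi_5\Phi_7$ for p = 17. A Frobenius element at p conjugates $\tau_p$ to $\tau_p^{\,p}$.

### Step 5. A[ℓ] is irreducible for every ℓ

The number 7 is a primitive root modulo 11. For ℓ ≠ 7, 11, Frobenius at 7 therefore permutes the ten eigenlines of $\tau_7$ transitively, which proves irreducibility. For ℓ = 7, the characteristic polynomial of $\tau_3$ is irreducible.

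Let ℓ = 11. Through $\tau_7$, the module $T_{11}A$ is free of rank one over $\mathbb Z_{11}[\zeta_{11}]$. So $\tau_7$ has a single Jordan block on A[11], and A[11] is indecomposable.

On the other hand, 17 is a primitive root modulo 5 and modulo 7. Under the decomposition group at 17, the module A[11] is thus an orthogonal sum of irreducible submodules of dimensions 4 and 6. A proper nonzero Galois submodule would be one of these. Its orthogonal complement would then split A[11], a contradiction.

### Step 6. The transvections act irreducibly

Let R be the normal subgroup of $\Gamma_\ell$ generated by its transvections. By Clifford's theorem, A[ℓ] is a direct sum of nontrivial irreducible R-modules. A transvection acts nontrivially on exactly one summand. Its centre lies in that summand and is orthogonal to the others.

The summands are therefore mutually orthogonal, nondegenerate and pairwise non-isomorphic. They are permuted transitively by $\Gamma_\ell$. So either R is irreducible, or there are five summands, each a plane.

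Suppose that there are five planes. An element of order 11 from Step 4 preserves each of them. The single Jordan block excludes ℓ = 11. Hence 11 divides ℓ² − 1, and ℓ ≥ 23.

Let χ be the sign character of the Galois action on the planes. We claim that χ is unramified at every odd prime p. An element that permutes the planes with a cycle of even length has two eigenvalues λ and −λ. For p = 3, 7, 17, the element $\sigma_p$ has no such pair. For the other odd primes p ≠ ℓ, inertia is unipotent by Steps 1 and 2.

It remains to treat p = ℓ. Wild inertia is a pro-ℓ group, so it fixes each plane. If χ were ramified, tame inertia would have an orbit of even length. The sum of the planes in that orbit would be isomorphic to its twist by the quadratic character of inertia. So two tame characters occurring in A[ℓ] would have a ratio of order 2.

However, A is semistable at ℓ. By Raynaud's theorem [R, Corollaire 3.4.4], each such character is a product of fundamental characters with exponents 0 or 1. Taking one fundamental character ψ of a common level d, each has the form $\psi^a$ with $0\le a\le(\ell^d-1)/(\ell-1)$. No two such exponents differ by $(\ell^d-1)/2$. This proves the claim.

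Hence χ factors through $\mathbb Q(\zeta_8)$. Since 17 ≡ 1 (mod 8), it is trivial on Frobenius at 17.

Now $\tau_{17}$ has order 35 and trace −2 ≠ 0, so it does not act on the planes as a 5-cycle. It therefore fixes each plane. The five planes carry the eigenvalue pairs
$$\zeta_5^{\pm1},\quad\zeta_5^{\pm2},\quad\zeta_7^{\pm1},\quad\zeta_7^{\pm2},\quad\zeta_7^{\pm3}.$$
Frobenius at 17 permutes these pairs as the product of a transposition and a 3-cycle. This permutation is odd, a contradiction.

So R is irreducible. For odd ℓ, an irreducible subgroup of $\mathrm{Sp}_{10}(\mathbb F_\ell)$ generated by transvections is the whole group [ZS]. This proves (i).

### Step 7. The image modulo 2

By McLaughlin's classification of irreducible groups generated by transvections over $\mathbb F_2$ [Mc], the group R is $\mathrm{Sp}_{10}(\mathbb F_2)$, $\mathrm O^\pm_{10}(\mathbb F_2)$, $S_{11}$ or $S_{12}$. The symmetric groups act on the even subsets of {1,…,12} modulo complementation, with pairing |y ∩ y′| mod 2. They act absolutely irreducibly and have no outer automorphisms. So in these two cases $\Gamma_2=R\subset S_{12}$.

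By Step 1, formula (3) and the Picard–Lefschetz formula, inertia at 5 contains an element acting on A[2] by
$$s(y)=y+\sum_{i=1}^4\langle y,\delta_i\rangle\delta_i .$$
Here the $\delta_i$ are pairwise orthogonal and their only relation is $\sum\delta_i=0$. Thus s is an involution, s − 1 has rank 2, and ⟨y, sy⟩ = 0 for all y.

No involution in $S_{12}$ has these properties. If it fixes a letter i and moves a letter j, then y = {i,j} has ⟨y, sy⟩ = 1. If it has no fixed letter, then s − 1 has rank 4. This excludes the symmetric groups.

If R is orthogonal, its quadratic form is unique, so $\Gamma_2$ preserves it. The element $\tau_{17}$ splits A[2] into orthogonal subspaces of dimensions 4 and 6, with isometries of orders 5 and 7. We have $5\nmid|\mathrm O_4^+(\mathbb F_2)|=72$ and $7\nmid|\mathrm O_6^-(\mathbb F_2)|=51840$. So the two subspaces have types − and +, and the form has type −.

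In all cases, $\Gamma_2$ contains O(q) for a quadratic form q of minus type that refines the Weil pairing.

### Step 8. Transitivity on 2-adic Lagrangians

The restriction of q to a Lagrangian of A[2] is linear. It is nonzero because q has minus type. Any two such Lagrangians are therefore isometric, and by Witt's theorem O(q) permutes them transitively.

Let Γ(2ᵏ) be the level 2ᵏ subgroup of $\mathrm{Sp}_{10}(\mathbb Z_2)$. The group Γ(2) is transitive on the Lagrangians with a given reduction modulo 2. So it suffices to show that the Galois image contains Γ(2).

For v ∈ A[2], put $\theta_v=\langle\cdot,v\rangle v$. These maps span $\mathfrak{sp}_{10}(\mathbb F_2)\cong\Gamma(2^k)/\Gamma(2^{k+1})$ for every k ≥ 1. Those with q(v) = 1 already span it. Indeed, if v ≠ 0 and q(v) = 0, choose an anisotropic plane in $v^\perp$. In the 3-space spanned by v and this plane, the six vectors other than 0 and v have q = 1. The sum of θ over this 3-space is zero, because θ is quadratic in its argument.

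The centres of the Galois conjugates of (6) reduce to every v with q(v) = 1. The 2ᵏ-th powers of these conjugates therefore generate Γ(2ᵏ)/Γ(2ᵏ⁺¹) for every k ≥ 1. The Galois image is closed, so it contains Γ(2).

This proves (ii), and Theorem B follows from Theorem C. ∎

## References

- [AC] N. A'Campo, Tresses, monodromie et le groupe symplectique, *Comment. Math. Helv.* 54 (1979).
- [AD] S. Anni, V. Dokchitser, Constructing hyperelliptic curves with surjective Galois representations, *Trans. AMS* 373 (2020).
- [CO] C.-L. Chai, F. Oort, Abelian varieties isogenous to a Jacobian, *Ann. of Math.* 176 (2012).
- [EGS] P. Engel, O. de Gaay Fortman, S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, preprint (2025).
- [FS] R. Friedman, R. Smith, Degenerations of Prym varieties and intersections of three quadrics, *Invent. Math.* 85 (1986).
- [FT] W. Feit, J. Tits, Projective representations of minimum degree of group extensions, *Canad. J. Math.* 30 (1978).
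- [GS] O. de Gaay Fortman, S. Schreieder, Abelian varieties with no power isogenous to a Jacobian, *Compos. Math.* 161 (2025).
- [GSh] O. de Gaay Fortman, A. N. Shankar, Powers of abelian varieties over $\overline{\mathbb Q(t)}$ not isogenous to a Jacobian, arXiv:2511.19410.
- [Gw] T. Gwena, Degenerations of cubic threefolds and matroids, *Proc. AMS* 133 (2005).
- [Ha] C. Hall, An open-image theorem for a general class of abelian varieties, *Bull. LMS* 43 (2011).
- [Hi] H. Hilden, Three-fold branched coverings of S³, *Amer. J. Math.* 98 (1976). See also J. Birman, B. Wajnryb, 3-fold branched coverings and the mapping class group of a surface, Lecture Notes in Math. 1167 (1985).
- [KL] P. Kleidman, M. Liebeck, On a theorem of Feit and Tits, *Proc. AMS* 107 (1989).
- [L1] A. Landesman, A. Swaminathan, J. Tao, Y. Xu, Surjectivity of Galois representations in rational families of abelian varieties, *Algebra Number Theory* 13 (2019); arXiv:1608.05371.
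- [L2] A. Landesman, A. Swaminathan, J. Tao, Y. Xu, Lifting subgroups of symplectic groups over ℤ/ℓℤ, *Res. Number Theory* 3 (2017); arXiv:1607.04698.
- [LS] V. Landazuri, G. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, *J. Algebra* 32 (1974).
- [Mc] J. McLaughlin, Some subgroups of $\mathrm{SL}_n(\mathbb F_2)$, *Illinois J. Math.* 13 (1969).
- [Mi] R. Miranda, Triple covers in algebraic geometry, *Amer. J. Math.* 107 (1985).
- [Mu] D. Mumford, Prym varieties I, in *Contributions to Analysis*, Academic Press, 1974.
- [MZ] D. Masser, U. Zannier, Abelian varieties isogenous to no Jacobian, *Ann. of Math.* 191 (2020).
- [P] R. Pink, A combination of the conjectures of Mordell–Lang and André–Oort, Progr. Math. 235 (2005).
- [R] M. Raynaud, Schémas en groupes de type (p,…,p), *Bull. SMF* 102 (1974).
- [SGA7] A. Grothendieck, *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288 (1972).
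- [ST] A. N. Shankar, J. Tsimerman, Abelian varieties not isogenous to Jacobians over global fields, arXiv:2105.02998.
- [T1] J. Tsimerman, The existence of an abelian variety over $\overline{\mathbb Q}$ isogenous to no Jacobian, *Ann. of Math.* 176 (2012).
- [T2] J. Tsimerman, Abelian varieties are not quotients of low-dimension Jacobians, arXiv:2302.05860.
- [Z] Yu. G. Zarhin, Hyperelliptic jacobians without complex multiplication, doubly transitive permutation groups and projective representations, arXiv (January 2002).
- [ZS] A. E. Zalesskii, V. N. Serezhkin, Linear groups generated by transvections, *Math. USSR Izv.* 10 (1976).
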